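# Sum–ratio exponent 3/2 via the product formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $|A\pm A|\,|A/A|\ge |A|^{3-o(1)}$ for every finite $A\subset\mathbb C\setminus\{0\}$. The exponent 3 is optimal. It follows that the sum–ratio and difference–ratio exponents are at least $3/2$, and that $|A\pm A|\,|AA|^2\ge|A|^{4-o(1)}$. We also raise the real sum–product exponent from $\frac43+\frac1{303}$ to $\frac43+\frac1{87}$.

## 1. Introduction

### Previous results

The sum–product problem of Erdős and Szemerédi asks how small $\max(|A+A|,|AA|)$ can be. Its standard variants replace sums by differences, or products by ratios.

Solymosi [So] proved $|A+A|^2|AA|\ge|A|^{4-o(1)}$ for real sets. His argument gives the exponent $4/3$ for sums against either products or ratios. Konyagin and Rudnev [KR] extended this to $\mathbb C$. They noted that the argument does not seem to apply to differences, for which they obtained $40/31$ against ratios and $50/39$ against products.

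Konyagin and Shkredov [KS] passed $4/3$ over $\mathbb R$, and Basit and Lund [BL] did so over $\mathbb C$. After improvements by Rudnev–Stevens, Bloom, Cushman and others, the real record is $135/101=1.3366\ldots$, due to Zhang, Wang and Zeng [ZWZ].

For differences against ratios, Bloom [Bl] obtained $5428/4175=1.3001\ldots$ over $\mathbb R$. He also showed that the exponent $3/2$ would follow from his conjecture on "control". I know of no earlier exponent above $135/101$ for any of the four variants over $\mathbb R$. In the other direction, the real sum–product exponent is now known to be less than 2 [BSSZ].

### New results

Put $r(n)=\lceil\exp(\sqrt{\log n}\,\log\log n)\rceil=n^{o(1)}$.

**Theorem 1.** *There is an absolute constant $C$ such that the following holds for all large $n$, with $r=r(n)$. Let $X,Y\subset\mathbb C^\times$ have $n$ elements each, and let $G_0\subset X\times Y$ omit at most $r^{-C}n^2$ pairs. Then*
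$$|X+Y|\cdot|\{x/y:(x,y)\in G_0\}|\ge r^{-C}n^3 .$$

Taking $X=A$ and $Y=\pm A$, and using Ruzsa's inequality $|A|\,|A/A|\le|AA|^2$, gives the following.

**Corollary 2.** *For finite $A\subset\mathbb C^\times$ and either choice of sign,*
$$|A\pm A|\,|A/A|\ge|A|^{3-o(1)},\qquad |A\pm A|\,|AA|^2\ge|A|^{4-o(1)}.$$
*In particular,*
$$\max(|A\pm A|,|A/A|)\ge|A|^{3/2-o(1)},\qquad \max(|A-A|,|AA|)\ge|A|^{4/3-o(1)}.$$

The first inequality is sharp, up to the $o(1)$, for both arithmetic and geometric progressions.

The second says that $|AA|\le K|A|$ implies $|A\pm A|\ge|A|^{2-o(1)}/K^2$. A bound with an unspecified power of $K$ was known [Mu]. The second inequality also implies the bound $|A-A|^3|AA|^5\ge|A|^{10-o(1)}$ of [MRSS].

**Theorem 3.** *For finite $A\subset\mathbb R$, $\ \max(|A+A|,|AA|)\ge|A|^{39/29-o(1)}$.*

Here $39/29=1.3448\ldots$. I do not obtain the exponent $3/2$ with $AA$ in place of $A/A$.

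The method also gives a statement about multiplicative groups with polynomial dependence on the rank.

**Theorem 4.** *Let $X,Y\subset\mathbb C$ have $n$ elements each. If the nonzero elements of $X+Y$ lie in $k\ge1$ cosets of a subgroup of $\mathbb C^\times$ of rank at most $r$, where $r\ge1$, then $n\ll k\,r^{165}$.*

### Method and credit

If $X/Y$ is small, a typical pair $(x,y)$ has many dilates $(fx,fy)$ in $X\times Y$. Section 2 lets us take the multipliers $f$ from a group of small rank. If $X-Y$ is also small, the differences then lie in few cosets of that group.

Section 3 shows that this is impossible. Suppose $x-y$ and $x'-y$ lie in the same coset.

- A congruence $x\equiv y$ that is rare among all pairs essentially forces $x\equiv x'$.
- A common congruence holds for $(x,x')$ at least as often as for $(x,y)$, by Cauchy–Schwarz.

The product formula therefore forces near-equality in Cauchy–Schwarz. Small rank allows us to break that near-equality.

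Combining positivity with the product formula is the idea behind Gallagher's larger sieve and adelic equidistribution. I recall the use of nested partitions at all places, with random grids at the infinite ones, from 2026 work of OpenAI on pinned distances. I also recall a related positivity argument for the Erdős–Turán problem on prime factors of pairwise sums of integers. I cannot give precise references for these two, and use no result from them.

Section 2 adapts region growing (Leighton–Rao) and Indyk's choice of shells for nearest-neighbour search. Section 5 uses the Katz–Koester inclusion and the clusters of [KS].

### Notation

Constants in $\ll$ and $O(\cdot)$ are absolute.

Let $F$ be a number field. For a place $v$, let $|\cdot|_v$ extend the usual absolute value on $\mathbb Q_v$, and put $d_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. Then
$$\sum_{v\mid\infty}d_v=1,\qquad \sum_v d_v\log|z|_v=0\quad(z\in F^\times).$$
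Let $\mathcal L$ be the space of finitely supported real functions on the places, with norm $\|f\|=\sum_v d_v|f_v|$. Put $\ell(z)=(\log|z|_v)_v\in\mathcal L$.

Every finite-dimensional normed space has an *Auerbach basis*: a basis of unit vectors whose coordinate functionals have norm 1.

## 2. Passing to small rank

For $G\subset F^\times\times F^\times$, write $X(G),Y(G),Q(G)$ for the sets of values of $x,y,x/y$ on $G$.

**Lemma 5.** *Let $n$ be large and $r=r(n)$. Every nonempty $G$ with $|G|\le n^2$ has a nonempty subset $G'$ such that $\ell(Y(G'))$ has affine dimension at most $r$ and*
$$\frac{|G'|}{|Y(G')|}\ge r^{-C_1}\frac{|G|}{|Y(G)|},\qquad \frac{|G'|}{|X(G')||Q(G')|}\ge r^{-C_1}\frac{|G|}{|X(G)||Q(G)|},$$
*where $C_1$ is absolute.*

*Proof.* Put $L=\log n$, $P=L^3$ and $\varepsilon=100\log L/\sqrt L$. We claim that one of the following holds.

1. Some subset of size at least $|G|/4$ satisfies the dimension condition.
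2. For some $\beta\le r^{-1/2}$, there is a nonempty subset of size at most $\beta|G|$ whose first quotient is $\gg\beta^\varepsilon$ times that of $G$, and whose second quotient is $\gg1/L$ times that of $G$.

Iterating the claim proves the lemma. Indeed, alternative 2 occurs at most $4L/\log r$ times, and the product of the numbers $\beta$ is at least $n^{-2}$. The total loss is at most $4n^{2\varepsilon}O(L)^{4L/\log r}=r^{O(1)}$.

To prove the claim, first discard each $y$ that occurs less than half the average number of times. Let $e\ge|G|/2$ be the number of remaining pairs, and let $\mu(S)$ be the proportion of them with $y\in S$. Every set $S$ of remaining values satisfies
$$|S|\le2\mu(S)|Y(G)|.\tag{1}$$

*Peeling off outliers.* Let $Y_1$ be the set of remaining values. Suppose $Y_i$ has been defined and $\mu(Y_i)\ge1/2$. If $\ell(Y_i)$ has affine dimension at most $r$, alternative 1 holds.

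Otherwise the affine functions of $\ell(y)$ form a subspace of $L^2(Y_i,\mu)$ of dimension greater than $r$. The sum of the squares of an orthonormal basis is at least $r$ at some point. Hence some such function $\theta$ has norm 1 and $\max|\theta|\ge\sqrt r$.

Put $m_j=\mu\{y\in Y_i:|\theta(y)|>r^{1/4}P^j\}$ and $J=\lfloor\log r/(5\log P)\rfloor$. Then $m_0\le r^{-1/2}$, $m_J\ge n^{-2}$ and $(1+\varepsilon)^J\ge2L$. So $m_{j+1}\ge m_j^{1+\varepsilon}$ for some $j<J$. Rescaling $\theta$ gives an affine function $\theta_i$ for which
$$S_i=\{y\in Y_i:|\theta_i(y)|>1\},\qquad O_i=\{y\in Y_i:|\theta_i(y)|>P\}$$
satisfy $0<\mu(S_i)\le r^{-1/2}$ and $\mu(O_i)\ge\mu(S_i)^{1+\varepsilon}$.

Put $Y_{i+1}=Y_i\setminus O_i$ and continue. If alternative 1 never occurs, we finish with
$$\sum_i\mu(O_i)>\tfrac12,\qquad\sum_i\mu(S_i)^{1+\varepsilon}\le1.\tag{2}$$

*Cutting a graph.* Regard each remaining pair $(x,y)$ as an edge joining $x$ to $\lambda=x/y$ in a bipartite graph without isolated vertices. Since $\ell(y)=\ell(x)-\ell(\lambda)$, there are functions $\phi_i$ on the vertices with $\phi_i(x)-\phi_i(\lambda)=\theta_i(y)$. The *volume* of a vertex set is the sum of its degrees in this graph.

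Start with all vertices in one part. At stage $i=1,2,\ldots$, split parts as follows until $\phi_i$ varies by at most $P$ on every part.

Suppose it varies by more than $P$ on a part $U$, and let $t$ be its median on $U$, weighted by degree. Changing signs if necessary, assume $\max_U\phi_i>t+P/2$. The sets $U_j=\{z\in U:\phi_i(z)>t+j\}$, for $0\le j\le P/2$, are nonempty and have at most half the volume of $U$. Since volumes lie between 1 and $2n^2$, some $j$ satisfies
$$\operatorname{vol}(U_j\setminus U_{j+1})\le\frac{\operatorname{vol}(U_j)}{32L}.$$
Split $U_j$ off from $U$, and call its vertices *light* for this split.

Each vertex is light at most $4L$ times, so the light sets have total volume at most $8Le$. An edge cut by the above split with $|\theta_i(y)|\le1$ has an endpoint in $U_j\setminus U_{j+1}$. Over all stages, there are therefore at most $e/4$ such edges.

An edge with $y\in O_i$ is cut by the end of stage $i$. Thus at least $e/2$ edges are cut, and an edge cut at stage $i$ has $y\in Y_i$. It follows that at least $e/4$ edges are cut at a stage $i$ for which $y\in S_i$.

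At least $e/8$ of these edges have their light endpoints on the same side. Assume it is the $Q$ side, the other case being identical. Let $G_i$ consist of those cut at stage $i$. Then $\sum_i|Q(G_i)|\le4L|Q(G)|$. By (2), some $i$ satisfies
$$\frac{|G_i|}{e}\ge\frac1{16}\left(\mu(S_i)^{1+\varepsilon}+\frac{|Q(G_i)|}{4L|Q(G)|}\right).$$
Since $Y(G_i)\subset S_i$, this and (1) give alternative 2 with $\beta=\mu(S_i)$. ∎

## 3. Differences occupy many cosets

Let $X,Y\subset F$ be disjoint sets of size $n$. Let $r\le R\le e^r$ be integers, and let $V\subset\mathcal L$ be a subspace of dimension at most $R$. In this section $r$ need not equal $r(n)$.

A *row block* is a set $B\times\{y\}\subset X\times Y$ such that the vectors
$$\ell(x-y)-\ell(x'-y)\qquad(x,x'\in B)$$
span a subspace of $V$ of dimension at most $r$. We usually denote the block by $B$. *Column blocks* are defined symmetrically. Subsets of blocks are blocks.

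**Proposition 6.** *If $r$ exceeds an absolute constant, it is impossible that every set of at least $r^{-15}n^2$ pairs in $X\times Y$ contains both a row block and a column block of size $R^{150}$.*

### 3.1. Cells

At a finite place $v$, consider the closed balls of $F$, each labelled by its radius $\rho>0$. Give this family the measure $d\rho/\rho$ times counting measure.

At an infinite place, embed $F$ in $\mathbb C$ and take a random dyadic grid. This consists of nested partitions into half-open squares of side $2^{j+\xi}$, $j\in\mathbb Z$. Here $\xi\in[0,1)$ and the orientation are uniform, and each partition is uniformly translated. To construct it, translate level 0 uniformly, subdivide downwards, and choose independently among the four possible groupings at each higher level. Give each square mass $\log2$.

Call each of these families a *tree*, and its members *cells*. In any tree, the cells containing a given point are nested.

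Let $T$ be the space of all trees, with the measure $\sigma$ under which the trees at $v$ have total mass $d_v$. Let $T_\infty$ be its archimedean part, and let $v(t)$ be the place of a tree $t$. Integrating the measures on the individual trees against $\sigma$ gives a measure $\omega$ on all cells.

**Lemma 7.**

(a) *For distinct $x,y,z\in F$ and each place $v$,*
$$\int_{\text{cells at }v}(1_{x,y\in E}-1_{z,y\in E})\,d\omega(E)=d_v(\log|z-y|_v-\log|x-y|_v).$$
*In particular, the integral over all cells is zero.*

(b) *Let $S\subset F$ be finite and $y\in F\setminus S$. Let $o_v$ be the maximum minus the minimum of $\log|x-y|_v$ over $x\in S$. For measurable $T'\subset T$, the cells of trees in $T'$ that contain $y$ and some but not all of $S$ have measure at most*
$$\int_{T'}o_{v(t)}\,d\sigma(t)+O\big(\sigma(T'\cap T_\infty)^{1/2}\big).$$

*Proof.* The local statements are immediate at finite places. Fix an infinite place.

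For (b), let $a$ and $b$ be the least and greatest distances from $y$ to $S$. A relevant square has side at least $a/\sqrt2$, so those of side at most $b$ have total mass at most $o_v+O(1)$. The square of side $\rho$ containing $y$ misses a point of $S$ with probability at most $4b/\rho$. Hence the number of relevant squares of side greater than $b$ has a geometric tail, and so a bounded second moment. Cauchy–Schwarz gives (b).

For (a), let $\psi(u)$ be the probability that two points at distance $u$ share a square of a randomly placed unit grid. Then $\psi(u)=1-O(u)$, and $\psi(u)=0$ for $u>\sqrt2$. The integral converges absolutely by (b), and by Frullani's formula it equals
$$d_v\int_0^\infty\Big(\psi\Big(\frac{|x-y|}\rho\Big)-\psi\Big(\frac{|z-y|}\rho\Big)\Big)\frac{d\rho}\rho=d_v\log\frac{|z-y|}{|x-y|}.$$
The last assertion of (a) is the product formula. ∎

### 3.2. Proof of Proposition 6

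Suppose that every set of at least $r^{-15}n^2$ pairs contains both kinds of block. Put
$$\delta=r^{-5},\qquad\eta=\delta^3/(2R),\qquad m=R^{150}.$$
Note that $n\ge m\ge\eta^{-9}$.

**Step 1: covering most pairs by blocks.** Greedily choose disjoint row blocks of size $m$ until fewer than $\delta^3n^2$ pairs are uncovered. Separately, do the same with column blocks.

While some point lies in more than $\delta n$ uncovered pairs of either system, delete that point and all pairs containing it. Whenever a block drops below $\delta^2m$ pairs, *dissolve* it, meaning that its pairs become uncovered.

After $k$ deletions, at most $2kn/m$ blocks of each system have been dissolved. Therefore
$$k\delta n\le2\delta^3n^2+4\delta^2kn,$$
so $k\le4\delta^2n$. From now on $X,Y$ denote the surviving sets.

For a cell $E$ put
$$p=\frac{|E\cap X|}{|X|},\qquad q=\frac{|E\cap Y|}{|Y|},\qquad s=p+q.$$
Call $E$ *small* if $s<\eta$. Let $\Omega$ be the set of cells that are not small and do not contain all of $X\cup Y$. Each of them contains two points and misses a third, so $\omega(\Omega)<\infty$ by Lemma 7(b).

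Take an Auerbach basis $(f_i)$ of $V$, and define a measure on $T$ by
$$d\nu(t)=\Big(1_{T_\infty}(t)+\sum_i|f_{i,v(t)}|\Big)\,d\sigma(t).$$
Its total mass is at most $2R$.

Let $T(x,y)$ be the set of trees in which some small cell contains both $x$ and $y$. Fix a tree and either one of the two points. By nesting, the tree belongs to $T(x,y)$ for at most an $\eta$ fraction of choices of the other point. So the mean of $\nu(T(x,y))$ over any row or column is at most $\delta^3$.

Remove from all blocks the pairs with $\nu(T(x,y))>\delta^2$. This uncovers at most a $\delta$ fraction of each row and column.

Finally, dissolve all blocks that now have fewer than $\eta^{-7}$ pairs. In the row system, this uncovers at most a fraction $\eta^{-7}/(\delta^2m)\le\delta\eta$ of each row. The same holds for columns in the column system.

We describe the row system; primed functions of $E$ below refer to the column system. Choose $(x,y)$ uniformly from $X\times Y$. Write $\mathbb E_c$ and $\mathbb E_u$ for expectations restricted to covered and uncovered pairs, **without normalisation**.

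For a covered pair, let $B$ be its block and choose $x'$ uniformly from $B\setminus\{x\}$. For a cell $E$, let $\chi$ be its indicator function and put $p_B=|E\cap B|/|B|$. Our construction gives, for $E\in\Omega$,
$$\mathbb E_u\,\chi(x)\ll\delta(p+\eta)\ll\delta s,\qquad\mathbb E_u(1-\chi(y))\ll\delta(1-q).\tag{3}$$

For $x,x'$ in a row block with base point $y$, put
$$D(x,x')=\|\ell(x-y)-\ell(x'-y)\|.$$
Every $f\in V$ satisfies $|f_v|\le\|f\|\sum_i|f_{i,v}|$. So Lemma 7(b), with $T'=T(x,y)$, gives
$$\omega\{E\text{ small}:x,y\in E,\ x'\notin E\}\ll\delta\,(1+D(x,x')).\tag{4}$$

Without the restriction to small cells, this measure is at most $D+O(1)$, by Lemma 7(b). It is also at least $D/2$: sum Lemma 7(a) over the places where $|x'-y|_v>|x-y|_v$, and use the product formula. Hence
$$1+D(x,x')\asymp1+\omega\{E\in\Omega:x,y\in E,\ x'\notin E\}.\tag{5}$$

Define
$$w(E)=(p-q)^2+pq(2-s)=p^2(1-q)+q^2(1-p),\qquad\Lambda=1+\int_\Omega w\,d\omega.$$
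Keeping the term with the larger of $p,q$ squared shows that
$$8w\ge s^2(2-s)\ge\min(s^2,2-s).\tag{6}$$

Let $e(E)=\mathbb E_c\,\chi(x)\chi(y)(1-\chi(x'))$. Let $h$ be the sum of $\mathbb E_cD(x,x')$ and its column analogue. Since $e\le\min(pq,1-p)\le8w$, (5) gives
$$1+h\asymp1+\int_\Omega(e+e')\,d\omega\ll\Lambda.\tag{7}$$

**Step 2: blocks are equidistributed.** Put
$$a(E)=\mathbb E_c(p_B-p)^2,\qquad b(E)=\mathbb E_u\,\chi(y)(\chi(x)-p)^2,$$
and $J=(p-q)^2+a+b+a'+b'$. We claim that
$$\int_\Omega J\,d\omega\ll\delta\Lambda.\tag{8}$$

By Lemma 7(a), with $x$ as the common point,
$$\int\mathbb E_c\big[\chi(x)\chi(x')-\chi(x)\chi(y)\big]\,d\omega=0.\tag{9}$$
By (4) and (7), small cells contribute at least $-O(\delta\Lambda)$. Cells containing all of $X\cup Y$ contribute zero.

For $E\in\Omega$,
$$\mathbb E_c\,\chi(x)\chi(x')=\mathbb E_c\,p_B^2-\mathbb E_c\frac{p_B(1-p_B)}{|B|-1}.$$
Since $|B|\ge\eta^{-3}$, the last expectation is at most $2\eta^3(1-p)$. This is $O(\delta w)$ by (6).

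Next, $\mathbb E_cp_B=\mathbb E_c\chi(x)$, so
$$\begin{aligned}
\mathbb E_c[p_B^2-\chi(x)\chi(y)]
&=a+\mathbb E_c[2p\chi(x)-p^2-\chi(x)\chi(y)]\\
&=a+p^2-pq-\mathbb E_u[2p\chi(x)-p^2-\chi(x)\chi(y)]\\
&=a+b+p^2-pq-\mathbb E_u[(1-\chi(y))(2p\chi(x)-p^2)].
\end{aligned}$$
The last bracket is at most both $2p\chi(x)$ and $1-\chi(y)$. By (3) and (6), its expectation is at most $O(\delta w)$.

Adding (9) to its column analogue now proves (8).

Of the block sizes, this argument used only that they are at least $\eta^{-3}$. Statements (3)–(7) survive subdivision of blocks, and $\Lambda$ does not change. Therefore **(8) remains true after any subdivision into blocks of size at least $\eta^{-3}$.**

**Step 3: $h\gg\Lambda$.** We have
$$pq(1-p)=\mathbb E\,\chi(y)(\chi(x)-p)^2=b+\mathbb E_c\,\chi(y)\big[p_B(1-p_B)+(p_B-p)^2\big]\le b+e+a.$$
Hence $w\le J+e+e'$. By (7) and (8), $\Lambda\ll1+h$. It remains to show that $h\gg1$.

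Fix an infinite place $v$, and regard $s=p+q$ as a measure on $\mathbb C$. Let $\rho>0$ be the least radius of a closed disc of mass at least $1/2$. Let $\gamma>0$ be a small absolute constant. By covering this disc, we find a disc $D_0$ of radius $\gamma^2\rho$ and mass $\gg\gamma^4$.

Let $E_0\subset E_1$ be the grid squares containing the centre of $D_0$ whose sides lie in $[\gamma\rho,2\gamma\rho)$ and $[\rho/4,\rho/2)$. With probability $1-O(\gamma)\ge1/2$, the square $E_0$ contains $D_0$, and $E_1$ contains the concentric disc of radius $20\gamma\rho$.

Consider such a grid. Minimality of $\rho$ gives $s(E_1)<1/2$, so both squares belong to $\Omega$. If $x,y\in E_0$ and $x'\notin E_1$, then $|x'-y|_v>3|x-y|_v$. Thus $h_v=\mathbb E_c\big|\log|x'-y|_v-\log|x-y|_v\big|$ satisfies
$$\begin{aligned}
h_v&\ge\mathbb E_c\big[1_{y\in E_0}\,p_B(E_0)(1-p_B(E_1))\big]\\
&\ge\tfrac14p(E_0)q(E_0)-\sqrt{J(E_0)}-\sqrt{J(E_1)}.
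\end{aligned}$$
Also $4p(E_0)q(E_0)\ge s(E_0)^2-J(E_0)$. It follows that $h_v+J(E_0)+J(E_1)\gg1$.

Integrating over grids and infinite places gives
$$1\ll h+\int_\Omega J\,d\omega\ll h+\delta(1+h).$$
So $h\gg1$, and hence $h\gg\Lambda$.

**Step 4: selecting blocks to split.** By symmetry, assume that the rows contribute at least half of $h$. For a row block $B$, let $h_B$ and $\Delta_B$ be the mean and maximum of $D(x,x')$ over distinct $x,x'\in B$. Then $\mathbb E_ch_B\ge c\Lambda$ for an absolute $c>0$.

By (5), for every $x\in B$ the mean of $D(x,x')$ over $x'\in B$ is $\ll1+\int_\Omega(1-p_B)\,d\omega$. The triangle inequality gives the same bound for $\Delta_B$. So, by (6),
$$\mathbb E_c\Delta_B\ll1+\int_\Omega(1-p)\,d\omega\ll\eta^{-2}\Lambda.$$

Call $B$ *good* if $h_B\ge c/2$ and $\Delta_B\le\eta^{-3}h_B$. The other blocks contribute at most $c/2+O(\eta\Lambda)$ to $\mathbb E_ch_B$. Hence
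$$\mathbb E_c\big[h_B1_{B\text{ good}}\big]\gg\Lambda.\tag{10}$$

**Step 5: splitting a good block.** Take an Auerbach basis $(g_i)$ of the space spanned by the differences in the definition of the block. It has at most $r$ elements. Write
$$\ell(x-y)=g_0+\sum_{i\ge1}z_i(x)g_i\qquad(x\in B),$$
choosing $g_0$ so that every $z_i$ has median 0 on $B$. Put $z(x)=\max_i|z_i(x)|$, and let $\bar z$ be its mean. Then $h_B\le2r\bar z$ and $z(x)\le\Delta_B$.

Points with $z(x)\ge\bar z/2$ contribute at least half of this mean. Their values lie in $O(\log(r/\eta))=O(r)$ dyadic ranges. Pigeonhole the range, the index attaining the maximum, and its sign. After changing the sign of a basis vector if needed, we obtain $H\ge\bar z/2$ and $i$ such that
$$B_1=\{x\in B:H\le z_i(x)=z(x)<2H\}$$
has relative size $\pi$ with
$$\pi H\gg\bar z/r^2\gg h_B/r^3.\tag{11}$$
Since $H\le\Delta_B\le\eta^{-3}h_B$, we have $\pi\ge\eta^4$. Also $rH\gg1$.

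At least a quarter of $B$ satisfies both $z_i(x)\le0$ and $z(x)\le4\bar z\le8H$. Let $B_2$ consist of $\lceil|B|/8\rceil$ such points, and put $B_3=B\setminus(B_1\cup B_2)$. All three parts have at least $\eta^{-3}$ elements.

Let $\mathcal S$ be the set of cells containing $y$ and some but not all of $B_1\cup B_2$. All coordinates are at most $8H$ in absolute value on $B_1\cup B_2$. So Lemma 7(b) gives
$$\omega(\mathcal S)\le16rH+O(1)\ll rH.$$

The means of $\ell(x-y)$ on $B_1$ and $B_2$ differ by at least $H$ in the $i$th coordinate, and hence in norm. By Lemma 7(a),
$$H\le\int_{\mathcal S}|p_{B_1}-p_{B_2}|\,d\omega.$$
By (4), applied in both orders to pairs in $B_1\times B_2$, small cells contribute $O(\delta rH)\le H/2$. All other cells of $\mathcal S$ lie in $\Omega$. Cauchy–Schwarz therefore gives
$$\int_\Omega(p_{B_1}-p_{B_2})^2\,d\omega\gg H/r.$$
With (11), this yields
$$\sum_{j=1}^3\frac{|B_j|}{|B|}\int_\Omega(p_{B_j}-p)^2\,d\omega\gg\frac{\pi H}{r}\gg\frac{h_B}{r^4}.$$

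Split every good block in this way. By (10), the subdivided system has $\int_\Omega a\,d\omega\gg r^{-4}\Lambda$. By (8), the same integral is $\ll r^{-5}\Lambda$. This is a contradiction for large $r$. ∎

## 4. Proofs of Theorems 1 and 4

In both theorems, replace $Y$ by $-Y$, so that we deal with $X-Y$. Pass to disjoint subsets of size $n'=\lfloor n/2\rfloor$, still called $X$ and $Y$.

Consider the $\mathbb Q$-algebra generated by $X\cup Y$ and the inverses of its nonzero elements and nonzero differences. By the Nullstellensatz, this algebra has a homomorphism to a number field $F$. The homomorphism is injective on $X\cup Y$ and preserves all additive and multiplicative relations. We may therefore assume $X,Y\subset F$.

**Proof of Theorem 4.** The ratios of differences lying in a common coset generate a group of rank at most $r$, and this remains true in $F$. Let $V$ be the span of its image under $\ell$. We may assume that $r$ is large, and take $R=r$.

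Every set of at least $r^{-15}n'^2$ pairs contains a row block and a column block of size at least $r^{-15}n'/k$. Proposition 6 gives $r^{-15}n'/k<r^{150}$. ∎

**Proof of Theorem 1.** Restrict $G_0$ to the new $X\times Y$, and put $Q=Q(G_0)$. Take $C\ge16$ and $\alpha=r^{-C_1-16}$.

*Choice of $V$.* A subspace $U\subset\mathcal L$ partitions each of $X$ and $Y$ into *$U$-classes*, according to the value of $\ell$ modulo $U$. Put
$$\Phi(U)=\frac1n\sum_{z\in X\cup Y}\log|\text{$U$-class of }z|,$$
so that $0\le\Phi\le\log n$. Choose a finite-dimensional $V$ maximising $\Phi(V)-\frac{\alpha}{8r}\dim V$. Then
$$\dim V\le R:=\lceil8r\log n/\alpha\rceil=r^{O(1)}.$$

Given a subspace $V_0$ of dimension at most $r$, call a point *stable* if its $V$-class makes up more than half of its $(V+V_0)$-class. Since $\Phi(V+V_0)-\Phi(V)\le\alpha/8$, at most $\alpha n/4$ points are unstable. Two stable points in the same $(V+V_0)$-class lie in the same $V$-class.

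*Finding blocks.* Any set of at least $r^{-15}n'^2$ pairs contains a set $G\subset G_0$ with $|G|\ge r^{-16}n^2$. Take $G'$ from Lemma 5. Put $Y_0=Y(G')$, and let $V_0$ be the span of the differences of $\ell(Y_0)$.

The first inequality of Lemma 5 gives $|G'|\ge\alpha n|Y_0|$, and so $|X(G')|\ge\alpha n$. The second then gives
$$\frac{|G'|}{|Q(G')|}\ge\tau:=\frac{\alpha^2n^2}{|Q|}.$$

Delete from $G'$ the pairs with $x$ unstable. Then delete the pairs whose ratio now occurs fewer than $\tau/4$ times. Each deletion removes at most $|G'|/4$ pairs. Call the remainder $G''$.

Suppose that $(x,y),(x_1,y_1)\in G''$ have the same ratio, and put
$$f=\frac{x_1}{x}=\frac{y_1}{y}=\frac{x_1-y_1}{x-y}.$$
Then $\ell(f)\in V_0$, because $y,y_1\in Y_0$. Since $x$ and $x_1$ are stable, also $\ell(f)\in V$. Distinct pairs with the same ratio have distinct differences.

Consequently, any coset of $V\cap V_0$ that contains some $\ell(x-y)$ with $(x,y)\in G''$ contains $\ell(d)$ for at least $\tau/4$ elements $d\in X-Y$. There are at most $4|X-Y|/\tau$ such cosets.

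Some $y$ occurs in at least $\alpha n/2$ pairs of $G''$. Sorting these pairs by coset gives a row block of size at least
$$\frac{\alpha n\tau}{8|X-Y|}=\frac{\alpha^3n^3}{8|X-Y||Q|}.$$
Interchanging $X$ and $Y$ gives a column block of at least the same size.

By Proposition 6, this quantity is less than $R^{150}=r^{O(1)}$. Hence $|X-Y||Q|\ge r^{-O(1)}n^3$. ∎

## 5. Proof of Theorem 3

We may assume $A\subset\mathbb R_{>0}$. Put $n=|A|$ and $Kn=\max(|A+A|,|AA|)$. Let $\lesssim$ and $\gtrsim$ hide factors $n^{o(1)}$. We must prove $K\gtrsim n^{10/29}$, so we may assume $K\le n^{4/11}$.

For a set $U$, write $U_\lambda=U\cap\lambda^{-1}U$. Its multiplicative energy is $\mathsf E(U)=\sum_\lambda|U_\lambda|^2$, and $\mathsf E(U)\ge|U|^4/|UU|$.

**A set that expands $A$ very little.** The pairs whose ratio has more than $2r^CK$ representations determine at most $n^2/(2r^CK)$ ratios. By Theorem 1, these pairs omit more than $r^{-C}n^2$ elements of $A\times A$. So for some $g\lesssim K$, there are $\gtrsim n^2/g$ ratios $\lambda$ with $g\le|A_\lambda|<2g$.

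We have $A\cdot A_\lambda\subset(AA)_\lambda$ and $\sum_\lambda|(AA)_\lambda|=|AA|^2$. Hence one of these sets $S=A_\lambda$ satisfies $|AS|\lesssim K^2g$.

**Regularisation.** Put $k=\sqrt{\log n}$, and choose a nonempty $B\subset A$ minimising $\mathsf E(B)/|B|^k$. Then $|B|\ge n^{1-3/k}\gtrsim n$. Moreover, every subset of $B$ of at least half its size has energy at least $2^{-k}\mathsf E(B)\gtrsim\mathsf E(B)$.

Put $M=|BS|/|B|$ and $\Theta=(n^4/K^{11})^{1/3}\ge1$. Then $1\le M\lesssim K^2g/n$, and therefore
$$M^4/g\lesssim K^8g^3/n^4\lesssim\Theta^{-3}.\tag{12}$$
In particular, $\Theta\lesssim K^{1/3}$.

Let $Z$ be the set of numbers with at least $|S|/(100M)$ representations as $bs$, where $b\in B$ and $s\in S$. At most 1% of the pairs $(b,s)$ have $bs\notin Z$. So
$$B'=\{b\in B:bs\in Z\text{ for at least three quarters of the }s\in S\}$$
contains at least half of $B$.

We have $1_Z\le\frac{100M}{|S|}\sum_{s\in S}1_{sB}$. The fourth root of the energy is a dilation-invariant norm on functions, and is monotone on nonnegative functions. Thus
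$$\mathsf E(Z)\ll M^4\mathsf E(B)\lesssim M^4\mathsf E(B').$$

By dyadic pigeonholing, choose $\tau$ and a set $\mathcal R$ of ratios such that $\tau\le|B'_\lambda|<2\tau$ on $\mathcal R$ and
$$|\mathcal R|\tau^2\gtrsim\mathsf E(B')\gtrsim n^3/K.\tag{13}$$
After discarding half of $\mathcal R$, we may also assume $|Z_\lambda|\lesssim M^2\tau$ on $\mathcal R$. Since $\tau\le n$ and $|\mathcal R|\tau\le n^2$, both $\tau$ and $|\mathcal R|$ are $\gtrsim n/K$.

**Linear equations.** Fix $\lambda_1,\lambda_2,\lambda_3\in\mathcal R$ and nonzero reals $c_1,c_2$. Let $I$ count the solutions of
$$c_1x_1+c_2x_2=x_3,\qquad x_i\in B'_{\lambda_i}.$$
Each $x_1$ satisfies $sx_1\in Z_{\lambda_1}$ for at least half of the $s\in S$. So there are at least $I|S|/2$ incidences between the points of $Z_{\lambda_1}\times B'_{\lambda_3}$ and the distinct lines
$$z\mapsto c_1z/s+c_2x_2\qquad(s\in S,\ x_2\in B'_{\lambda_2}).$$

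By the Szemerédi–Trotter theorem [ST], $u$ points and $v$ lines in $\mathbb R^2$ have $O((uv)^{2/3}+u+v)$ incidences. With (12), this gives
$$I\lesssim\tau^2\big((M^4/g)^{1/3}+M^2/g+1/\tau\big)\lesssim\tau^2/\Theta.\tag{14}$$

**Clusters.** Put $N=2\lceil\sqrt\Theta\rceil$, which is at most $|\mathcal R|$ for large $n$. Form $\lfloor|\mathcal R|/N\rfloor$ disjoint clusters of $N$ consecutive elements of $\mathcal R$. Put $P_\lambda=\{(x,\lambda x):x\in B'_\lambda\}$.

Within one cluster, form all sums of a point of $P_\lambda$ and a point of $P_{\lambda'}$ with $\lambda<\lambda'$. There are $\gg N^2\tau^2$ such sums, counted with multiplicity. They lie in $(A+A)^2$, and their slopes lie between the extreme slopes of the cluster. So different clusters give disjoint sets of sums.

We count coincidences $p_1+p_2=p_3+p_4$, where $p_i=(x_i,\lambda_ix_i)$. Those with $\{\lambda_1,\lambda_2\}=\{\lambda_3,\lambda_4\}$ number $O(N^2\tau^2)$. In any other coincidence, one slope, say $\lambda_4$, differs from the other three, and
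$$(\lambda_1-\lambda_4)x_1+(\lambda_2-\lambda_4)x_2=(\lambda_3-\lambda_4)x_3.$$
The values $x_1,x_2,x_3$ determine $x_4$. By (14), these coincidences number $\lesssim N^4\tau^2/\Theta\ll N^2\tau^2$.

By Cauchy–Schwarz, each cluster gives $\gtrsim N^2\tau^2$ distinct sums. Summing over clusters and using (13),
$$K^2n^2\ge|A+A|^2\gtrsim N|\mathcal R|\tau^2\gtrsim\frac{n^3}{K}\left(\frac{n^4}{K^{11}}\right)^{1/6}.$$
This rearranges to $K^{29}\gtrsim n^{10}$. ∎
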